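\documentclass[]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=cyan,linkcolor=magenta]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\wt}{\widetilde}
\newcommand{\del}{\partial}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\ssm}{\smallsetminus}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Vis}{Vis}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Fix}{Fix}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\title[]{Taut foliations are almost transverse to pseudo-Anosov flows}
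\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every cooriented taut foliation of a closed oriented hyperbolic $3$-manifold is almost transverse to a pseudo-Anosov flow, as conjectured by Thurston and by Gabai and Mosher. This was known for foliations without two-sided branching and for foliations of finite depth. In the presence of two-sided branching we build the flow out of the leftmost universal circle, which becomes the boundary of its flowspace.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed oriented hyperbolic $3$-manifold and let $\FF$ be a cooriented taut foliation of $M$. If $\FF$ is a fibration, then it is transverse to the suspension flow of a pseudo-Anosov homeomorphism. Thurston proposed that a transverse pseudo-Anosov flow should exist in general, and he introduced universal circles as a means of finding it \cite{Thu}. In the form that allows a dynamic blowup of the flow, the statement is also called the Gabai--Mosher conjecture; see \cite{BR}.

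Three cases are known. Calegari \cite{Cal00} and Fenley \cite{Fen02} treated $\R$-covered foliations, and Calegari \cite{Cal03} treated foliations with one-sided branching. Gabai and Mosher treated foliations of finite depth, in largely unpublished work \cite{Mos96} that is being completed by Landry and Tsang; see \cite{LT}. For a general foliation that is not Anosov, Calegari \cite{Cal06} obtained a pair of very full laminations transverse to $\FF$, but not a flow.

Much of the theory of foliations with two-sided branching has therefore taken the flow as a hypothesis. Given the flow, Fenley \cite{Fen09} described the shadows of leaves in the flowspace $\orb$, and Landry--Minsky--Taylor \cite{LMTuc} showed that $\del\orb$ is a universal circle for $\FF$. If the flow is also quasigeodesic, Fenley--Landry--Taylor \cite{FLT} showed that its Cannon--Thurston map induces the continuous extensions of all the leaves. In this article we run the shadow construction backwards, starting from a universal circle and ending with a flow.

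\begin{remark*}
We say that $\FF$ is \emph{almost transverse} to a pseudo-Anosov flow $\phi$ if it is transverse to a dynamic blowup of $\phi$; see \cite{Mos92} and \cite[Section 3]{LMTst}. Foliations are only assumed to be $C^0$. Accordingly, flows are taken up to orbit equivalence and transversality is topological: there are local product charts in which leaves are horizontal and orbits are vertical.
\end{remark*}

\subsection{Results}
Our main theorem confirms the conjecture.

\begin{theorem}\label{mainthm}
Every cooriented taut foliation of a closed oriented hyperbolic $3$-manifold is almost transverse to a pseudo-Anosov flow.
\end{theorem}

In the new case we can say which flow is obtained.

\begin{theorem}\label{thm:leftmost}
If $\FF$ has two-sided branching, then the flow in Theorem \ref{mainthm} can be chosen so that:
\begin{enumerate}
\item $\del\orb$ is equivariantly homeomorphic to the leftmost universal circle of $\FF$, as constructed in Proposition \ref{prop:circle};
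\item all perfect fits have the same sign;
\item every frontier chain of every shadow has length at most two.
\end{enumerate}
\end{theorem}

Landry--Minsky--Taylor asked whether universal circles of non $\R$-covered foliations come from transverse flows \cite[Conjecture 1.5]{LMTuc}. Part (1) shows that the action on the leftmost one does. This was open even for Anosov foliations \cite{Buc}. We do not address other universal circles, or whether the flow is quasigeodesic.

Together with the finiteness theorem of Gabai and Li \cite{GL}, Theorem \ref{mainthm} organizes all of the taut foliations of $M$ at once.

\begin{corollary}[Finitely many flows suffice]\label{cor:finite}
There are finitely many pseudo-Anosov flows on $M$ such that every cooriented taut foliation of $M$ is, after a homeomorphism of $M$, almost transverse to one of them.
\end{corollary}

The proof of Theorem \ref{mainthm} rests on one property of the leftmost circle. The arc lying over an ideal point of a leaf splits into a part that is invisible from above and a part that is invisible from below, and \emph{these two parts always occur in the same order}. Their chords generate a stable and an unstable lamination. We use the order to show that these laminations bind (Sections \ref{sec:walls}--\ref{sec:fits}), which gives a flowspace (Section \ref{sec:flowspace}). We then declare the chords to be the frontiers of shadows, and show that $\pi_1(M)$ acts properly on the resulting $3$-manifold (Section \ref{sec:shadows}).

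Several ingredients are due to others. The circle is that of Thurston and Calegari--Dunfield \cite{CD}. The laminations are those of Calegari \cite{Cal06}, and our study of their complementary regions follows \cite{Cal06, GK}. Frankel \cite{Fra} and Frankel--Landry \cite{FL} relate flowspaces to pairs of decompositions of a circle. Recovering a flow from a proper action on a line bundle over a plane is the method of \cite{BWZ, BFM}.

\section{The leaf space and the leftmost circle}

Write $G=\pi_1(M)$. By \cite{Cal01, Can} we may assume that the leaves of $\FF$ are smooth and hyperbolic. Let $\LL$ be the leaf space of $\wt\FF$, and let $E\to\LL$ be the circle bundle with fibers $\del\lambda$. The word \emph{leaf} refers to $\wt\FF$ unless we say otherwise. An element $g\ne1$ fixing a leaf acts on it as a hyperbolic isometry.

A leaf $\lambda$ cuts $\LL$ into a positive side $\LL^+(\lambda)$ and a negative side $\LL^-(\lambda)$. We write $\lambda<\mu$ if a positive transversal runs from $\lambda$ to $\mu$. We write $\lambda\prec\mu$ if $\mu\in\LL^+(\lambda)$ and $\lambda\in\LL^-(\mu)$. Two leaves are \emph{back to back} if each is on the negative side of the other, and \emph{face to face} if each is on the positive side of the other. \emph{Until the final proof we assume two-sided branching}, so that both kinds of pairs occur.

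Two leaves, together with the leaves separating them, form a \emph{zigzag path}. It consists of finitely many compact intervals, possibly degenerate and traversed in alternating directions, joined by \emph{jumps} between nonseparated leaves.

We need the leaf pocket theorem of \cite{CD} with a small addition, which is part (3) below.

\begin{lemma}\label{lem:markers}
There is a $G$-invariant family of continuous sections of $E$ over nondegenerate compact intervals, called \emph{markers}, which is closed under restriction and satisfies the following.
\begin{enumerate}
\item Two markers over the same interval are equal or disjoint.
\item For each $\lambda$, the markers that start at $\lambda$ have dense values in $\del\lambda$, as do those that end at $\lambda$.
\item Each marker is a uniform limit, from either side, of other markers over the same interval.
\end{enumerate}
\end{lemma}

\begin{proof}
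An $\epsilon$-marker is the section traced by a continuous family of leafwise geodesic rays that stay within transverse distance $\epsilon$ of one another. For small $\epsilon$ these satisfy (1) \cite[Section 6]{CD}. We show that each arc of $\del\lambda$ contains the values of uncountably many $\epsilon$-markers over a single interval starting at $\lambda$, and likewise ending at $\lambda$. We then keep the $\epsilon$-markers all of whose neighborhoods contain uncountably many others on both sides. The sections over an interval form a separable metric space, so this discards only countably many over each interval, and the lemma follows.

Let $\Sigma$ be a minimal set of $\FF$. Some $a\ne1$ fixes a leaf $\kappa$ over $\Sigma$ \cite[Section 5]{CD}. We find an interval $\tau\subset\LL$, and generators $a_1,a_2$ of a quasi-isometrically embedded free semigroup in $G$, with $a_i^{-1}\tau\subset\tau$.

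If $\kappa$ can be chosen with noncyclic stabilizer, take a Schottky subgroup $\langle a_1,a_2\rangle$ of the stabilizer and a short interval $\tau=[\kappa,\mu]$, and invert the generators as needed. Do the same below $\kappa$. Otherwise translates of $\kappa$ accumulate on $\kappa$, and $a$ moves the nearby ones. After changing $\kappa$ and inverting $a$, we may assume that $a^{-1}$ contracts an interval $\tau$ to its endpoint $\kappa$, and that the interior of $\tau$ contains leaves over $\Sigma$. By minimality, $b^{-1}\kappa$ is interior to $\tau$ for some $b$ not commuting with $a$. Take $a_1=a^N$ and $a_2=a^Nb$ with $N$ large.

In both cases each infinite word in $a_1,a_2$ gives a uniformly quasigeodesic leafwise ray along which the holonomy of $\tau$ is defined. Taking $\tau$ short or $N$ large makes this holonomy eventually as thin as we like, on a neighborhood of any fixed width. So there is a Cantor set of $\epsilon$-markers over $\tau$.

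A half-plane in $\lambda$ contains arbitrarily large disks, so it accumulates on some $\Sigma$. It therefore meets translates of the corresponding transversal at points arbitrarily deep inside it. From such a point the complement of its ideal arc subtends a small angle, so uncountably many of the markers lie in that arc.
\end{proof}

Arcs of circles are closed, nondegenerate and counterclockwise, and inequalities between points of an arc refer to this direction. Given monotone maps $\pi_\lambda\colon S\to\del\lambda$, a \emph{fiber of $\lambda$} is a point preimage of $\pi_\lambda$. We say that $\lambda$ \emph{collapses} an arc contained in one of its fibers.

\begin{proposition}\label{prop:circle}
There is a circle $S$ with an orientation-preserving $G$-action, and a continuous equivariant map $\LL\times S\to E$ restricting to monotone degree one maps $\pi_\lambda$, with the following properties.
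\begin{enumerate}
\item No arc is collapsed by every leaf.
\item Each fiber $[\alpha,\beta]$ of $\lambda$ contains a point $c$ such that every leaf of $\LL^+(\lambda)$ collapses $[\alpha,c]$ and every leaf of $\LL^-(\lambda)$ collapses $[c,\beta]$. When nondegenerate, these are called an \emph{$s$-arc} and a \emph{$u$-arc} of $\lambda$, and both are called \emph{frontier arcs}.
\item If $\lambda,\mu$ are back to back, then an $s$-arc of $\lambda$ and an $s$-arc of $\mu$ cover $S$.
\item Let $[c,\beta]$ be a $u$-arc of $\lambda$ and let $y\in(c,\beta]$. There is $\kappa\ge\lambda$ such that each leaf of $[\lambda,\kappa]$ has a $u$-arc starting at $c$ and containing $y$, while leaves arbitrarily close above $\kappa$ do not collapse $[c,y]$.
\end{enumerate}
The mirror images of (3) and (4) also hold.
\end{proposition}

Here and below, the \emph{mirror image} of a statement is obtained by reversing the coorientation of $\FF$ and the orientation of $S$. This exchanges $s$ with $u$ and preserves (2). We use mirror images freely, and we reserve the letters $\alpha,c,\beta$ for the points in (2).

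\begin{proof}
This is the construction of \cite[Section 6]{CD}, with attention paid to one-sided continuity. Work in the fiberwise universal cover $\wt E$, and write $x\mapsto x+1$ for the deck translation.

\emph{Comparable leaves.} A \emph{staircase} over $[\lambda,\mu]$ is a finite subdivision with a marker over each piece, such that each marker starts strictly to the left of the point where the previous one ends. Staircases exist by Lemma \ref{lem:markers}(2). Let $T_{\lambda\mu}(x)$ be the supremum of the tops of staircases with bottom less than $x$. Let $T_{\mu\lambda}(y)$ be the infimum of the bottoms of staircases with top greater than $y$. These are finite, since a staircase cannot cross from left to right one that steps in the opposite direction.

Both maps are monotone and commute with the deck translation. The first is left continuous and the second is right continuous. By Lemma \ref{lem:markers}(3), a staircase can be perturbed to have a step at any given intermediate leaf $\kappa$. Hence $T_{\lambda\mu}=T_{\kappa\mu}T_{\lambda\kappa}$, and similarly downward. Trapping a value between two nearby markers shows that both maps depend continuously on the target leaf.

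\emph{Jumps.} Suppose that $\mu_t$ increases to two distinct leaves $\kappa,\kappa'$, and that $z_t,z_t'\in\mu_t$ converge to points of $\kappa,\kappa'$. The distance from $z_t$ to $z'_t$ in $\mu_t$ tends to infinity. So among any three markers ending at $\kappa'$, at least two are seen from $z_t$ close to the direction of $z_t'$. They cannot cross the markers ending at $\kappa$, so this direction converges to a point $q\in\del\kappa$. Define $q'\in\del\kappa'$ symmetrically.

Define $T_{\kappa\kappa'}(x)$ to be the limit in $\wt E_{\kappa'}$ of $T_{\kappa\mu_t}(x)$. For $x$ strictly between consecutive lifts $\wt q$ and $\wt q+1$, the limit is a fixed lift $\wt q'$ of $q'$. The same holds for $x=\wt q$, by right continuity and comparison with markers ending at $\kappa'$. Thus $T_{\kappa\kappa'}=\wt q'$ on $[\wt q,\wt q+1)$, and $T_{\kappa'\kappa}=\wt q+1$ on $[\wt q',\wt q'+1)$. Leaves approached from above are treated in the same way, and give left continuous step functions.

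\emph{Sections.} Define $T_{\lambda\mu}$ in general by composing along the zigzag path, and put $s_x(\mu)=T_{\lambda\mu}(x)$ for $x\in\wt E_\lambda$. Each $s_x$ is a continuous section. On the side of a leaf $\kappa$ not containing $\lambda$, it agrees with $s_{s_x(\kappa)}$. The map $T_{\lambda\mu}$ is left continuous if $\mu\in\LL^+(\lambda)$, and right continuous if $\mu\in\LL^-(\lambda)$.

We claim that any two sections $s_x,s_y$ are pointwise comparable. For a single interval or jump from $\kappa$ to $\kappa'$, the definitions give
\[
v\lhd T_{\kappa'\kappa}(w)\iff T_{\kappa\kappa'}(v)\lhd' w.
\]
Here $\lhd$ is $\le$ if $\kappa'\in\LL^+(\kappa)$ and is $<$ otherwise, while $\lhd'$ is $\le$ if $\kappa\in\LL^-(\kappa')$ and is $<$ otherwise. These equivalences concatenate along the zigzag path between the leaves of $x$ and $y$. So one inequality between $s_x$ and $s_y$ holds along the whole path, and at each jump it is strict at one of the two leaves. By continuity it also holds at leaves approaching a jump, and at limits of all these leaves. Beyond these, both sections are transported by the same monotone maps. This proves the claim.

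Let $\wt S$ be the set of all sections comparable to every $s_x$. Since some $s_x$ passes through each point of $\wt E$, the set $\wt S$ is totally ordered, order isomorphic to $\R$, and consists of continuous sections. Let $S=\wt S/\Z$, and let $\pi_\lambda$ be evaluation. Property (1) is immediate.

For (2), let $c=s_x$. A section $s\le s_x$ through $x$ satisfies $s\ge s_{x'}$ for all $x'<x$, so it equals $s_x$ on $\LL^+(\lambda)$ by left continuity. The other half is symmetric.

For (3), the maps $T_{\lambda\nu}$ with $\nu\in\{\mu\}\cup\LL^+(\mu)$ are all constant on the same interval $[q,q+1)$. So all of these leaves collapse the complement of the $s$-arc of $\lambda$ over $q$. By (1) and (2), this complement lies in an $s$-arc of $\mu$.

For (4), write $c=s_x$. Suppose that the sections $y$ and $c$ agree on all leaves above $\lambda$. Then they agree at the first leaf $\kappa'$ after any jump out of these leaves. Beyond $\kappa'$ we have $c=s_{c(\kappa')}$ and $y\ge c$, so they agree there too by (2). This gives $y=c$, which is false. So they differ at some $\mu>\lambda$. Let $[\lambda,\kappa]$ be the maximal initial segment of $[\lambda,\mu]$ on which they agree. For $\nu\in[\lambda,\kappa]$ and $w=c(\nu)$ we have $c\le s_w<y$. So $s_w$ agrees with $c$ on $[\lambda,\nu]$, and hence everywhere. This says that the $u$-arc of $\nu$ containing $y$ starts at $c$.
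\end{proof}

\begin{lemma}\label{lem:arcs}
If $\lambda\prec\mu$, then each $s$-arc of $\lambda$ lies in an $s$-arc of $\mu$. If $\lambda,\mu$ are face to face, then their $s$-arcs are disjoint. Any two $s$-arcs are nested, are disjoint, or cover $S$, and there exist two disjoint $s$-arcs.
\end{lemma}

\begin{proof}
The first claim follows from Proposition \ref{prop:circle}(1),(2). If $\lambda,\mu$ are face to face, their $s$-arcs have disjoint interiors by the mirror image of Proposition \ref{prop:circle}(3). They cannot share an endpoint, since then one leaf would collapse an arc ending at the initial point of one of its fibers. These facts and Proposition \ref{prop:circle}(3) give the trichotomy. Some leaf has an $s$-arc, and by tautness every leaf lies above a translate of it. So every leaf has an $s$-arc, and we may take two leaves that are face to face.
\end{proof}

\section{Chords and walls}\label{sec:walls}

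Regard $S$ as the boundary of an open round disk $\D$, with straight chords. The chord spanning an $s$-arc is an \emph{$s$-chord}. By Lemma \ref{lem:arcs} these do not cross, so their closure is an invariant lamination $\Lambda^s$. Its elements are the \emph{stable chords}. A chord is \emph{$s$-free} if it crosses no $s$-chord. Thus an $s$-free chord with an endpoint interior to an $s$-arc lies in that arc. The lamination $\Lambda^u$ of \emph{unstable chords} is the mirror image.

A leaf \emph{sees} a chord $\ell$ if it separates the endpoints of $\ell$, and then $\ell$ determines a geodesic in the leaf. The set $\Vis(\ell)$ of such leaves is open. It is nonempty because $\LL$ is connected and neither arc of $\ell$ is collapsed by every leaf. Its components are the \emph{sheets} of $\ell$.

By Proposition \ref{prop:circle}(3), back to back leaves never both see an $s$-free chord. So any two leaves in a sheet $J$ of such a chord have a common upper bound in $J$, and the leaves of $J$ above a given one form a ray. We may therefore speak of \emph{high} leaves of $J$, and of its \emph{top end}. For the same reason, every leaf that sees an $s$-chord of $\mu$ satisfies $\lambda\prec\mu$.

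Distinct chords can determine the same geodesic, so we pull the geodesics apart. For $x\in\lambda$, let $\nu_x$ be the pullback to $S$ of visual measure at $x$. Fix a nonatomic probability measure $\nu^0$ of full support on $S$, and a smooth partition of unity $\{\rho\circ g^{-1}\}_{g\in G}$ on $\wt M$ with $\rho$ compactly supported. Put
\[
\bar\nu_x=(1-\epsilon)\nu_x+\epsilon\sum_{g\in G}\rho(g^{-1}x)\,g_*\nu^0 .
\]
Let $\ell$ span the arc $A$. For $\epsilon$ small, the set $\{x:\bar\nu_x(A)=\frac12\}$ meets exactly the leaves that see $\ell$. It meets each of them in one line close to the geodesic of $\ell$, because the normal derivative of $\nu_x(A)$ is bounded below near that geodesic. Its components are properly embedded planes, one for each sheet, which we call \emph{walls}. Since $\bar\nu_x$ has full support, distinct noncrossing chords have disjoint walls. We often name a wall by its chord.

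A \emph{wall system} $\WW$ is a nonempty closed invariant union of walls of stable chords. It projects to a lamination of $M$ transverse to $\FF$. A \emph{region} is the completion of a component of $\wt M\ssm\WW$. Each boundary wall of a region has an \emph{outer arc}, on the side away from the region.

\begin{lemma}\label{lem:regions}
Let $\WW$ be a wall system.
\begin{enumerate}
\item The stabilizer of a wall is trivial or infinite cyclic.
\item A region $X$ has finitely many boundary walls. Any two are joined by a chain of boundary walls in which consecutive ones come arbitrarily close. The regions with at least three boundary walls have infinite cyclic stabilizers and fall into finitely many orbits.
\item If $\lambda$ meets $X$, then the outer arcs of the boundary walls meeting $\lambda$ cover $\del\lambda$. So their geodesics coincide or bound a finite ideal polygon. We denote this geodesic or polygon by $X_\lambda$.
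\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $P$ be a wall with sheet $J$, and let $K$ be the subgroup of its stabilizer fixing both endpoints of the chord. The plane $P$ is foliated by lines, with leaf space $J$. For $k\in K\ssm\{1\}$ and $\lambda\in J$ high, the leaves $\lambda$ and $k\lambda$ are comparable. So the annulus $P/\langle k\rangle$ has an embedded core that is a leaf or a transversal. Hence the line field has winding number zero along every essential simple closed curve in $P/K$. By the Poincar\'e--Hopf formula, $P/K$ contains no essential pair of pants. Since $G$ is torsion free and contains no $\Z^2$, the claim follows.

(2) We use the standard decomposition of a complementary region \cite{GK}. With $H=\Stab(X)$, the manifold $X/H$ is an interval bundle with short fibers outside a compact submanifold $N$. All but finitely many complementary regions in $M$ are entirely interval bundles, and for these the claims are clear.

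Otherwise every boundary component of $X/H$ meets $N$, and by (1) it is a plane or an annulus. So we can enlarge $N$ until the base of the bundle is a finite union of half-open annuli. Then $\pi_1(N)=H$, and $\del N$ is a union of disks and annuli. Since $N$ is aspherical and $H$ contains no $\Z^2$, it is a ball or a solid torus. In the first case $X$ has two boundary walls. In the second, $H$ is cyclic and each boundary wall has a stabilizer of finite index in $H$. The chains come from the connectedness of the preimage of $\del N$ in $X$, and from the fact that the fibers shrink in the ends.

(3) Otherwise $X\cap\lambda$ contains a half-plane. Its deep points lie over a compact part of $X/H$, hence in a set of at most linear growth. This is impossible, since $\lambda$ has exponential growth and meets each lifted foliation chart in at most one plaque.
\end{proof}

\begin{lemma}\label{lem:nofans}
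Let $\WW$ be a minimal wall system. No wall of $\WW$ is isolated, and no three walls meeting a common leaf share an endpoint in $S$. Consequently no wall of $\WW$ has a chord $(v,z)$ lying strictly between two $s$-free chords $(v,x)$ and $(v,y)$.
\end{lemma}

\begin{proof}
An isolated wall would project to a closed surface, contrary to Lemma \ref{lem:regions}(1).

Call a wall \emph{pinned at $v$} if it is the middle one of three walls that meet a common leaf and share the endpoint $v$. All nearby walls are then pinned at $v$. A wall pinned at both endpoints would be isolated. So if one wall is pinned, then by minimality all are, and the point $v$ is a locally constant function on $\WW$. By cocompactness and Lemma \ref{lem:regions}(2), it extends to a locally constant function on $\wt M$. Hence all walls share one endpoint $v$.

By Lemma \ref{lem:regions}(3), each leaf is then foliated by the geodesics ending at the image of $v$. Take an $s$-arc not containing $v$, and a leaf that does not collapse it. Some wall has an endpoint interior to this arc, and so crosses its chord. This is a contradiction.

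For the last claim, all walls close to $(v,z)$ would have to end at $v$.
\end{proof}

\begin{lemma}\label{lem:cusp}
Let $\WW$ be minimal and let $[\alpha,c]$ be an $s$-arc. Let $\ell=(\alpha,b)$ be $s$-free, with $b\notin[\alpha,c]$, and let $J$ be a sheet of $\ell$. There is a region $X$ such that for every $\mu\in J$ the following hold. The geodesic of $\ell$ lies in $X_\mu$. The arc $\pi_\mu[\alpha,b]$ is covered by outer arcs of boundary walls meeting $\mu$, each of which lies in $[\alpha,c]$ or in $[c,b]$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:nofans}, no wall of $\WW$ has a chord $(\alpha,z)$ with $z\in(c,b)$. Walls accumulating on the wall of $\ell$ from the side of $[\alpha,b]$ would have this form. So a single region $X$ is adjacent to that side. An outer arc of $X$ that overlaps $[\alpha,b]$ is a proper subarc. If it contained $c$ in its interior, its chord would again have the excluded form. Now apply Lemma \ref{lem:regions}(3).
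\end{proof}

\section{Periodic walls}

If $g\ne1$ fixes a leaf $\kappa$, then $\Fix(g)\subset S$ lies in two fibers of $\kappa$. We call them the \emph{attracting} and \emph{repelling} fibers. Their endpoints attract and repel, respectively, from the outside.

\begin{lemma}\label{lem:holonomy}
Let $g$ fix $\kappa$, and let $A$ be a $g$-invariant arc in the attracting fiber. Every leaf close to $\kappa$ that does not collapse $A$ is moved strictly toward $\kappa$ by $g$.
\end{lemma}

\begin{proof}
Let $Z$ be an arc disjoint from the attracting fiber and containing the repelling fiber in its interior. Let $f(\mu)$ be the Liouville measure of $\pi_\mu A\times\pi_\mu Z$. Near $\kappa$ this is continuous. Since $g^{-1}Z$ lies in the interior of $Z$, we have $f(g\mu)<f(\mu)$ whenever $f(\mu)>0$. If such a $\mu$ were not moved toward $\kappa$, then $g^{-n}\mu$ would converge to a fixed leaf with $f>0$, which is impossible.
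\end{proof}

A $g$-invariant stable chord $\ell$ is \emph{attracting} if $g^n\ell'\to\ell$ for some stable chord $\ell'$ having no endpoint in common with $\ell$. It is \emph{repelling} if it is attracting for $g^{-1}$. We will use the following observation.
\begin{itemize}
\item[($*$)] Let $\ell$ be a $g$-invariant boundary wall of a region of a minimal system. If one endpoint of $\ell$ attracts on the outer side, then $\ell$ is attracting.
\end{itemize}
Indeed, the iterates of a nearby wall converge to a chord sharing that endpoint with $\ell$. This chord is $\ell$, since otherwise the walls accumulating on $\ell$ would contradict Lemma \ref{lem:nofans}.

\begin{lemma}\label{lem:top}
Let $\ell\in\Lambda^s$ be attracting for $g$, and let $J$ be a $g$-invariant sheet of $\ell$. Then $g\lambda>\lambda$ for all high $\lambda\in J$.
\end{lemma}

\begin{proof}
By approximation there is an $s$-chord $m$, of some leaf $\mu$, with $g^nm\to\ell$ and with endpoints in two components $B_1,B_2$ of $S\ssm\Fix(g)$.

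Suppose the conclusion fails. Then either $g$ fixes an increasing cofinal sequence $\lambda_n\in J$, or it moves high leaves down. In the second case put $\lambda_n=g^{-n}\lambda$ for a high leaf $\lambda$. In both cases $\lambda_n$ sees $m$ for large $n$. Moreover, for compact arcs $K_i\subset B_i$, the Liouville measure of $K_1\times K_2$ in $\lambda_n$ tends to $0$. This is because the arcs $g^nK_i$ converge to the endpoints of $\ell$.

Since $\lambda_n\prec\mu$, the $\lambda_n$ converge to a leaf $\kappa$ on the zigzag path to $\mu$, with $\kappa\preceq\mu$. This leaf does not see $\ell$. By the measure estimate it collapses one of the $B_i$, say $B_1$. The endpoint of $m$ in $B_1$ is not interior to an $s$-arc of $\kappa$, by Lemma \ref{lem:arcs}. So a terminal segment of $B_1$ lies in a $u$-arc of $\kappa$, and likewise for $g\kappa$.

Both $\kappa$ and $g\kappa$ are limits of the top end of $J$. If distinct, they would be back to back and would have disjoint $u$-arcs. So $g\kappa=\kappa$, and all of $B_1$ lies in a $u$-arc.

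If $\kappa$ collapsed $B_2$ as well, then $\ell$ would lie in this $u$-arc and could not be seen from below. So $B_2$ is one of the two intervals between the attracting and repelling fibers, and $\ell$ lies in the attracting fiber. Lemma \ref{lem:holonomy} now gives $g\lambda_n>\lambda_n$, a contradiction.
\end{proof}

In particular, an invariant wall cannot be both attracting and repelling. The same is true of a region.

\begin{lemma}\label{lem:types}
Suppose that $g$ fixes each boundary wall of a region $X$ of a minimal system. Then no leaf meets both an attracting and a repelling boundary wall of $X$.
\end{lemma}

\begin{proof}
Let $\ell_1$ be attracting and $\ell_2$ repelling, with sheets $J_1,J_2$, and suppose that $J=J_1\cap J_2$ is nonempty. By Lemma \ref{lem:top}, $J$ is not cofinal in both sheets. So its top end converges to a leaf of one of them. This leaf is fixed by $g$ and does not see the other chord. By Lemma \ref{lem:holonomy}, $g$ moves all high leaves of $J$ in one direction. Inverting $g$ and exchanging the indices if necessary, assume that it moves them up.

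Then $J$ is not cofinal in $J_2$, so its top end converges to a fixed leaf $\kappa\in J_2\ssm J_1$. By Lemma \ref{lem:holonomy}, the outer arc of $\ell_1$ lies in the attracting fiber $[\alpha,\beta]$ of $\kappa$. It is not collapsed from below, so it starts in $[\alpha,c)$.

Since $X_\kappa$ is $g$-invariant, it is the axis of $g$. Let $\ell_3$ be the boundary wall meeting $\kappa$ whose outer arc contains the points just before $\alpha$. That arc ends no later than the outer arc of $\ell_1$ begins, and it cannot end inside the $s$-arc. So it ends at $\alpha$, and $\ell_3$ is attracting by ($*$).

Now $\kappa$ meets both $\ell_3$ and $\ell_2$. Repeating the argument gives an infinite increasing sequence of leaves $\kappa$, each determined by a pair of boundary walls. This contradicts Lemma \ref{lem:regions}(2).
\end{proof}

Consider a stable chord $(a,x^s)$ and an unstable chord $(a,x^u)$ with a common endpoint. They form a \emph{positive pair} if, going counterclockwise from $a$, one meets $x^u$ strictly before $x^s$. Otherwise they form a \emph{bad pair}; this includes the case that they are equal. The two chords $(\alpha,c)$ and $(c,\beta)$ of a fiber form a positive pair. Badness is preserved by mirror images and by nondegenerate limits.

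\begin{lemma}\label{lem:axis}
If $g\ne1$ fixes $\kappa$, then the two chords of a bad pair cannot both determine the axis of $g$ in $\kappa$.
\end{lemma}

\begin{proof}
Suppose they do. Name the two fixed fibers $F_i=[\alpha_i,\beta_i]\ni c_i$ so that $a\in F_2$. Then $x^s\le x^u$ in $F_1$. The point $a$ is interior to neither frontier arc, so $a\in\{\alpha_2,c_2,\beta_2\}$. Let side I of the axis be the one facing $(\beta_1,\alpha_2)$, and let side II be the other.

Fix minimal stable and unstable wall systems. A finite polygon cannot be $g$-invariant, so the geodesics of each system accumulate on the axis from both sides. Those close to the axis are asymptotic to it, since they do not cross their translates. Such a \emph{spiraling} chord has one endpoint in some $F_i$, and by Lemma \ref{lem:nofans} this endpoint is moved by $g$. So it is interior to the $u$-arc if the chord is stable, and to the $s$-arc if the chord is unstable. A spiraling chord cannot cross the member of the bad pair of its own type. This gives the following necessary conditions for spiraling into each fiber:
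\[
\begin{array}{l|cccc}
 & \text{stable, I} & \text{stable, II} & \text{unstable, I} & \text{unstable, II}\\ \hline
F_1 & & x^s>c_1 & x^u<c_1 & \\
F_2 & a>c_2 & a<\beta_2 & a>\alpha_2 & a<c_2
\end{array}
\]
If $a<c_2$, the third column gives $x^s\le x^u<c_1$. If $a>c_2$, the second column gives $x^u\ge x^s>c_1$. So in every case either $a\le c_2$ and $x^s\le c_1$, or $a\ge c_2$ and $x^u\ge c_1$. These alternatives are mirror images, and we assume the first.

Then stable chords spiral into $F_1$ on side I and into $F_2$ on side II. Their iterates converge to invariant walls $\ell_{\rm I}$ and $\ell_{\rm II}$, ending at $\alpha_2$ and $\alpha_1$ respectively. One of these is attracting and the other is repelling.

The points $\alpha_1,\alpha_2$ are joined by a chain of stable chords with vertices among $\alpha_1,c_1,\alpha_2,c_2$. So any wall between $\ell_{\rm I}$ and $\ell_{\rm II}$ ends at one of these four points. By Lemma \ref{lem:nofans} there are only finitely many such walls. Since no wall is isolated, there are none. Thus $\ell_{\rm I}$ and $\ell_{\rm II}$ are equal or bound a common region. After passing to a power of $g$, this contradicts Lemma \ref{lem:top} or Lemma \ref{lem:types}.
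\end{proof}

\section{Perfect fits}\label{sec:fits}

We now show that there are no bad pairs, beginning with those visible in a single leaf.

\begin{proposition}\label{prop:visible}
No leaf sees both chords of a bad pair.
\end{proposition}

\begin{proof}
Suppose one does. Translate points far along the two asymptotic rays into a compact set, and pass to a limit. This gives a bad pair $\ell^s=(a,x^s)$, $\ell^u=(a,x^u)$ with the same geodesic in some leaf, so that $x^s\le x^u$ in a common fiber. Let $J$ be the sheet of $\ell^s$ containing that leaf. In each of two cases we contradict Lemma \ref{lem:axis}.

\emph{Case 1: some leaf of $J$ does not collapse $[x^s,x^u]$.} Then some $\kappa\in J$ collapses this arc and is a limit of leaves $\mu_n$ that do not. Up to mirror image, $\mu_n<\kappa$. Then $x^s=\alpha$ is the initial point of an $s$-arc $[\alpha,c]$ of $\kappa$, and the $\mu_n$ do not collapse this $s$-arc.

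Let $X$ be the region given by Lemma \ref{lem:cusp} for $\ell^s$ and a minimal system. Some boundary wall with outer arc in $[\alpha,c]$ meets infinitely many $\mu_n$. Let $J_1$ be its sheet. This wall misses $\kappa$, so $X$ has at least three boundary walls, and some $g\ne1$ fixes them all.

Let $J_2$ be the sheet of a boundary wall meeting $\kappa$. Then $\kappa$ is the unique leaf of $J_2$ to which the top end of $J_1\cap J_2$ converges. So $g\kappa=\kappa$. Hence $X_\kappa$, which contains the geodesic of $\ell^s$, is the axis of $g$.

\emph{Case 2: the two chords have the same geodesic throughout $J$.} Consider all bad pairs together with a sheet on which this happens. They form a closed invariant family, which is cocompact once a point on the stable wall is marked. Choose a minimal subfamily $\mathcal C$. Its stable and unstable walls form minimal systems $\WW^s$ and $\WW^u$.

We claim that $\WW^s$ has a region with at least three boundary walls. If not, its geodesics foliate every leaf. Follow two very close geodesics until they are distance $1$ apart, and take a limit. This gives two asymptotic geodesics in some leaf, and hence infinitely many with a common ideal point. Let $[\alpha,\beta]$ be the fiber over that point. For each of the corresponding pairs, the stable endpoint in $[\alpha,\beta]$ is at most the unstable one. So one of these two endpoints is $\alpha$, $c$ or $\beta$. This contradicts Lemma \ref{lem:nofans} for $\WW^s$ or $\WW^u$, and proves the claim.

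So some $g\ne1$ fixes a wall of $\WW^s$ and the endpoints of its chord. By minimality, translates of this wall accumulate on it. Only finitely many translates are $g$-invariant, because wall stabilizers are cyclic and maximal cyclic subgroups of $G$ are malnormal. Choose a pair in $\mathcal C$ whose stable wall is a nearby translate that is not $g$-invariant.

After inverting $g$ if necessary, the iterates of this pair move toward the invariant wall and converge to a $g$-invariant pair in $\mathcal C$. By Lemma \ref{lem:nofans}, $g$ moves both endpoints of both chords of the chosen pair. So both limiting chords are attracting. Their common sheet contains no leaves that are back to back or face to face, so it is an interval. By Lemma \ref{lem:top} and its mirror image, $g$ moves its high leaves up and its low leaves down. So $g$ fixes one of its leaves, and there both chords determine the axis.
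\end{proof}

\begin{lemma}\label{lem:straddle}
Let $[\alpha,\beta]\ni c$ be a fiber of $\lambda$.
\begin{enumerate}
\item No stable chord joins $c$ to a point of $(c,\beta]$.
\item An $s$-free chord with both endpoints in $[\alpha,\beta]$ lies in $[\alpha,c]$ or in $[c,\beta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(c,y)$ be such a chord, and take $\kappa$ from Proposition \ref{prop:circle}(4). This chord forms a bad pair with the $u$-chord of $\kappa$ starting at $c$. Some leaf just above $\kappa$ sees both, contrary to Proposition \ref{prop:visible}.

(2) Otherwise the chord is $\ell=(\alpha,b)$ with $\alpha<c<b$. By Proposition \ref{prop:circle}(4), some $\mu>\lambda$ does not collapse $[\alpha,b]$. Replace $\lambda$ by the last leaf of $[\lambda,\mu]$ that does. We still have $\alpha<c<b$, for the new point $c$, and now all leaves just above $\lambda$ lie in one sheet $J$ of $\ell$.

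Let $y\in(c,b]$, and take $\kappa$ from Proposition \ref{prop:circle}(4). Each leaf of $(\lambda,\kappa]$ has $[\alpha,c]$ as an $s$-arc, followed by a $u$-arc that misses $b$. So it sees $\ell$. Hence some leaf of $J$ does not collapse $[c,y]$. The region of Lemma \ref{lem:cusp} therefore has a boundary wall whose outer arc lies in $[c,b]$ and starts in $[c,y)$. As $y$ is arbitrary and there are finitely many boundary walls, one of these arcs starts at $c$. This contradicts (1).
\end{proof}

By part (2), if $\lambda$ does not see an $s$-free chord, then neither does any leaf on one of the two sides of $\lambda$. Hence \emph{$\Vis(\ell)$ is connected for every $s$-free chord $\ell$}, and such a chord has exactly one wall.

\begin{proposition}\label{prop:nobad}
There are no bad pairs.
\end{proposition}

\begin{proof}
Let $\ell^s,\ell^u$ be a bad pair. They span arcs $A^s=[a,x^s]$ and $A^u=[x^u,a]$ with disjoint interiors. By Proposition \ref{prop:visible}, the connected open sets $\Vis(\ell^s)$ and $\Vis(\ell^u)$ are disjoint. Let $\kappa$ be the first leaf outside $\Vis(\ell^s)$ on a zigzag path from the first set to the second. It is a limit of leaves in $\Vis(\ell^s)$, and it separates the two sets.

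Every leaf of $\Vis(\ell^s)$ collapses $A^u$, so $\kappa$ does too. Also $\kappa$ collapses one of the two arcs of $\ell^s$. This arc is not collapsed on the side of $\Vis(\ell^s)$, so by Lemma \ref{lem:straddle}(2) it is collapsed on the side of $\Vis(\ell^u)$. It therefore does not contain $A^u$, and it must be $A^s$.

So $A^u$ and $A^s$ lie in the two different frontier arcs of one fiber of $\kappa$. Since $A^u$ comes first, $a=c$ and $A^s$ lies in the $u$-arc. This contradicts Lemma \ref{lem:straddle}(1).
\end{proof}

\section{The flowspace}\label{sec:flowspace}

Fix minimal stable and unstable wall systems. They correspond to sublaminations $\Lambda^s_0\subset\Lambda^s$ and $\Lambda^u_0\subset\Lambda^u$ without isolated chords, and their regions correspond to the gaps. By Lemma \ref{lem:regions} and Proposition \ref{prop:circle}(1), each gap is a finite ideal polygon. The polygons have infinite cyclic stabilizers and fall into finitely many orbits. By malnormality, each $g\ne1$ preserves only finitely many of them.

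A \emph{stable class} is the vertex set of a polygon of $\Lambda^s_0$, or the pair of endpoints of a chord of $\Lambda^s_0$ that is not a side of a polygon. By Lemma \ref{lem:nofans}, distinct stable classes are disjoint. Their convex hulls partition $\D$, and each chord of $\Lambda^s$ joins two points of one class. Unstable classes are defined in the same way.

If the hulls of a stable and an unstable class meet in $\D$, then the classes have no common vertex, since otherwise two of their sides would form a bad pair. So the intersection of the hulls is a compact convex subset of $\D$, which we call a \emph{cell}. The cells form an upper semicontinuous decomposition. By Moore's theorem the quotient $\orb$ is a plane. Points converge in $\orb$ exactly when their classes accumulate only on the classes of the limit, so $G$ acts on $\orb$ by homeomorphisms.

A cell is \emph{singular} if it is a polygon with $2n\ge6$ sides, and \emph{regular} otherwise. The singular cells form a closed discrete subset of $\orb$. Chords close to a crossing pair also cross. So the classes define two transverse foliations near each regular point, and a singular point has a neighborhood made of $2n$ product \emph{quadrants}.

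For crossing chords $\ell\in\Lambda^s$ and $m\in\Lambda^u$, put $I(\ell,m)=\Vis(\ell)\cap\Vis(m)$.

\begin{lemma}\label{lem:interval}
The set $I(\ell,m)$ is a nonempty open interval. It contains the high leaves of $\Vis(\ell)$ above any one of its leaves, and the corresponding low leaves of $\Vis(m)$.
\end{lemma}

\begin{proof}
Suppose it is empty. As in Proposition \ref{prop:nobad}, some leaf $\kappa$ separates $\Vis(\ell)$ from $\Vis(m)$. It collapses an arc of $\ell$ and an arc of $m$, and these lie in frontier arcs of opposite types. This is impossible because the two arcs overlap.

The set is connected and contains no leaves that are back to back or face to face, so it is an interval. Let $\lambda\in I(\ell,m)$, and let $\mu>\lambda$ see $\ell$. Then $m$ is not in a $u$-arc of $\mu$, because $\lambda$ sees it. It is not in an $s$-arc of $\mu$, because that arc would contain $\ell$. So $\mu$ sees $m$. The remaining claim is the mirror image.
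\end{proof}

The endpoints of $\ell$ and $m$ cut $S$ into four arcs, which we call \emph{sectors}.

\begin{lemma}\label{lem:sector}
Let $\ell\in\Lambda_0^s$ and $m\in\Lambda_0^u$ cross, and let $\lambda\in I(\ell,m)$ collapse a sector $Q$.
\begin{enumerate}
\item If $Q$ lies in an $s$-arc of $\lambda$, then the chord of that arc belongs to the class of $\ell$ and crosses $m$.
\item If not, then some higher leaf of $I(\ell,m)$ does not collapse $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y^s\in\ell$ and $y^u\in m$ be the endpoints of $Q$. In (1), $y^s$ is an endpoint of the $s$-arc because $\lambda$ sees $\ell$. Then $y^u$ is interior to the $s$-arc, because the two classes have no common vertex.

For (2), suppose first that $Q=[y^u,y^s]$. Then $y^u\le c<y^s$, and we apply Proposition \ref{prop:circle}(4) with $y=y^s$. The leaves of $[\lambda,\kappa]$ see $\ell$, so they and the leaves just above $\kappa$ lie in $I(\ell,m)$.

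Now suppose that $Q=[y^s,y^u]$. Any leaf of $I(\ell,m)$ collapsing $Q$ has $Q$ inside one frontier arc. For otherwise $Q=[\alpha,\beta]$, and $c$ would be a vertex of both classes. By (1) and its mirror image, only finitely many frontier arcs can occur. So the leaves having $Q$ in an $s$-arc, and those having $Q$ in a $u$-arc, form disjoint closed subsets of $I(\ell,m)$. The second set contains $\lambda$. It omits all high leaves, since by Lemma \ref{lem:interval} these see any given unstable chord crossing $\ell$. By connectedness, some leaf above $\lambda$ lies in neither set.
\end{proof}

The next lemma is the source of properness.

\begin{lemma}\label{lem:sequence}
Let $\ell_n\in\Lambda_0^s$, $m_n\in\Lambda_0^u$ and $\lambda_n\in\LL$, and let $g_n\in G$ be distinct. Suppose that
\[
(\ell_n,m_n,\lambda_n)\to(\ell,m,\lambda)\quad\text{and}\quad g_n(\ell_n,m_n,\lambda_n)\to(\ell',m',\mu),
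\]
where both limiting pairs cross, $\lambda\in I(\ell,m)$, and $\mu\in I(\ell',m')$. After passing to a subsequence and possibly exchanging the two triples, there are sectors $Q$ of $(\ell,m)$ and $Q'$ of $(\ell',m')$ as follows. The sector $Q'$ corresponds under $g_n$ to the one opposite $Q$, and:
\begin{enumerate}
\item $Q$ lies in an $s$-arc of $\lambda$, and $Q'$ lies in a $u$-arc of $\mu$;
\item for each $\mu^-<\mu$ in $I(\ell',m')$, the leaves $g_n^{-1}\mu^-$ eventually stay in a compact subset of $I(\ell,m)$;
\item if $z$ is outside the fiber of $\lambda$ containing $Q$, then $g_nz$ accumulates only in the fiber of $\mu$ containing $Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take compact intervals $J\subset I(\ell,m)$ and $J'\subset I(\ell',m')$ with $\lambda$ and $\mu$ in their interiors, and choose transversals over them. For large $n$, both $J$ and $g_n^{-1}J'$ lie in the interval $I(\ell_n,m_n)$. So $K_n=J\cap g_n^{-1}J'$ is an interval containing $\lambda_n$.

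Each $\kappa\in K_n$ has two basepoints, $x(\kappa)$ from the first transversal and $y_n(\kappa)$ from the translate of the second. Their distance tends to infinity uniformly in $\kappa$. The geodesics of $\ell_n$ and $m_n$ pass uniformly close to both. So $y_n(\kappa)$ lies far toward one end of each geodesic, and by continuity these ends do not depend on $\kappa\in K_n$. They bound a sector whose visual measure from $x(\kappa)$ tends to zero. The visual measure of the opposite sector from $y_n(\kappa)$ also tends to zero.

Pass to a subsequence, and let $Q$ and $Q'$ be the limiting sectors. These do not depend on $J$ and $J'$. Claim (3) follows by looking in $\lambda_n$. Moreover, if $\kappa_n\in K_n$, then any limit of $\kappa_n$ in $J$ collapses $Q$, and any limit of $g_n\kappa_n$ in $J'$ collapses $Q'$.

Suppose that neither sector lies in an $s$-arc of its leaf. By Lemma \ref{lem:sector}(2), we can choose the tops of $J$ and $J'$ so that they do not collapse $Q$ and $Q'$ respectively. But the top of $K_n$ is the top of $J$ or of $g_n^{-1}J'$, which is a contradiction. So one sector lies in an $s$-arc. By the mirror argument one lies in a $u$-arc, and this proves (1).

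For (2), choose the bottom of $J$ so that it does not collapse $Q$, and let $\mu^-$ be the bottom of $J'$. For large $n$, the bottom of $K_n$ must then be $g_n^{-1}\mu^-$.
\end{proof}

\begin{lemma}\label{lem:singular}
Each polygon contains exactly one singular cell $o$. The classes $V^s,V^u$ of $o$ are interleaved in $S$. Some $g\in\Stab(o)$ fixes their vertices, with all sides of $V^s$ attracting and all sides of $V^u$ repelling. No other $g$-invariant class crosses $V^s$ or $V^u$.
\end{lemma}

\begin{proof}
We first show that \emph{chords $\ell\in\Lambda^s_0$ and $m\in\Lambda^u_0$ that are both attracting for an element $h$ cannot cross}. Suppose they do. By Lemmas \ref{lem:top} and \ref{lem:interval}, $h$ fixes a leaf $\kappa\in I(\ell,m)$. Apply Lemma \ref{lem:sequence} to the powers of $h$. It shows that the sector in the repelling fiber lies in a frontier arc, say the $s$-arc $[\alpha,c]$. By Lemma \ref{lem:sector}(1), $\ell$ is a side of a polygon having $\alpha$ as a vertex. The side whose outer arc ends at $\alpha$ is seen by $\kappa$, and it is repelling by ($*$). This contradicts Lemma \ref{lem:types}.

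Let $V^s$ be a polygon, and choose three of its vertices. The triangle they span is connected, so some unstable class $V^u$ has vertices in all three complementary arcs. This class is unique, and it gives a singular cell $o$. Some $g\neq1$ therefore fixes every vertex of $V^s$ and $V^u$.

Let $\ell,m$ be sides meeting at a corner of the cell. Translates of $\ell$ accumulate on $\ell$, and only finitely many of them are $g$-invariant. So either $\ell$ is attracting or repelling, or else both attracting and repelling chords accumulate on $\ell$. The same holds for $m$. By the first paragraph, one of $\ell,m$ is attracting and the other is repelling. Going around the cell, and inverting $g$ if necessary, its stable sides attract and its unstable sides repel.

Now iterate a chord of $\Lambda_0^u$ lying just outside an unstable side $m$ of the cell. The iterates move away from $m$ and converge to a point or to an attracting chord. By the first paragraph, such a chord does not cross the stable sides of the cell. Since cells are compact, it misses the hull of $V^s$ in $\D$. So $m$ cuts off exactly one vertex of $V^s$, and $g$ moves every unstable class that crosses $V^s$ beyond $m$. Together with the mirror statement, this proves the lemma.
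\end{proof}

Fix $o,V^s,V^u,g$ as in Lemma \ref{lem:singular}. The vertices of $V^s$ are sinks for $g$, and those of $V^u$ are sources. They correspond to the stable and unstable prongs at $o$. A frontier arc whose chord belongs to $V^s$ or $V^u$ \emph{splits} these vertices into those it contains and those it omits. The split is \emph{trivial} if only one vertex is omitted.

\begin{lemma}\label{lem:pinch}
Let $A$ be an $s$-arc whose chord belongs to $V^s$ and whose split is nontrivial. Then $A$ is an $s$-arc of a leaf fixed by $g$. Any such leaf has a $u$-arc, with chord belonging to $V^u$, that contains exactly the vertices omitted by $A$.
\end{lemma}

\begin{proof}
Write $A=[\alpha,c]$. By the mirror image of Proposition \ref{prop:circle}(4), $A$ is an $s$-arc of a leaf $\kappa$ that is a limit of the top end of $\Vis(\alpha,c)$. The same is true of $g\kappa$. Neither leaf collapses an arc ending at $\alpha$. So by Proposition \ref{prop:circle}(3) they are not back to back, and $g\kappa=\kappa$.

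Let $\kappa$ be any fixed leaf having $A$ as an $s$-arc. Since $\alpha$ is a sink, $A$ lies in the attracting fiber. The $u$-arc following $A$ contains no vertex of $V^u$. Otherwise its chord would belong to $V^u$, and the classes would share the vertex $c$. So all the omitted vertices lie in the repelling fiber $[\alpha',\beta']\ni c'$.

Let $y\in V^s$ be one of them. The points $\alpha',\beta'$ are not sinks, so they are not in $V^s$. If $y\in[\alpha',c']$, then the chord $(\alpha',c')$ would belong to $V^s$, which is impossible. So the $g$-invariant chord $(c',\beta')$ crosses $V^s$. By Lemma \ref{lem:singular} it belongs to $V^u$. Since $[c',\beta']$ contains every omitted vertex of $V^s$, the claim follows from the interleaving.
\end{proof}

\section{Shadows of leaves and the flow}\label{sec:shadows}

By Lemma \ref{lem:arcs}, the splits at $o$ that come from $s$-arcs do not cross one another. By Lemma \ref{lem:pinch} and its mirror image, the $u$-arcs give the same nontrivial splits. These splits are therefore the edges of a finite planar tree $T_o$, with the prongs attached to it. Orient each edge away from the side contained in the $s$-arc. Orient stable prongs inward and unstable prongs outward. Each side of a split has an odd number of prongs, so the orientations alternate around every vertex, and each vertex has valence at least four.

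Near $o$, the map $g^{-1}$ is topologically conjugate to the return map of a singular orbit of a pseudo-Anosov flow. The tree $T_o$ is invariant under $\Stab(o)$, and it is exactly the data of a dynamic blowup of this map \cite{Mos92, LMTst}. Blow up all the singular points equivariantly. We obtain a plane $\orb^\sharp$ with a $G$-action, and a proper equivariant map $\orb^\sharp\to\orb$ collapsing the trees. We use only two properties of the local model.
\begin{itemize}
\item[(B1)] The closure of a quadrant meets $T_o$ in the directed path from its stable prong to its unstable prong.
\item[(B2)] Let $p_n$ lie in one quadrant, with $p_n\to p\in T_o$ and $g^{-k_n}p_n\to q\in T_o$, where $k_n\to\infty$. Then there is a vertex $\gamma$ with $p\le\gamma\le q$ on this path.
\end{itemize}

Let $A$ be an arc spanned by a stable or unstable chord. Let $H(A)\subset\orb^\sharp$ be the closure of the set of regular points whose cells meet the open half-disk facing $A$. It is a closed half-plane bounded by a properly embedded line. If $A$ is a frontier arc giving a nontrivial split, then $H(A)\cap T_o$ is the subtree on the side of $A$, without the open edge. If the split is trivial, then $T_o\subset H(A)$. Define the \emph{shadow} of $\lambda$, and the space $W$, by
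\[
\Omega_\lambda=\orb^\sharp\ssm\bigcup\{H(A): A\text{ a frontier arc of }\lambda\},\qquad
W=\{(p,\lambda):p\in\Omega_\lambda\}\subset\orb^\sharp\times\LL .
\]
Put $I(p)=\{\lambda:p\in\Omega_\lambda\}$. Call a point \emph{generic} if neither of its classes is a polygon. Generic points are dense. If generic points converge to $p$, then along a subsequence their chords converge to a crossing pair $(\ell,m)$ in the classes of $p$. We call this a \emph{corner} of $p$.

\begin{lemma}\label{lem:W}
Each $\Omega_\lambda$ is a plane, and $W$ is open. For each corner $(\ell,m)$ of $p$, the set $I(p)$ is a nonempty open subinterval of $I(\ell,m)$.
\end{lemma}

\begin{proof}
The frontier arcs of $\lambda$ have disjoint interiors, and only finitely many exceed any given diameter. So the sets $H(A)$ are locally finite. Two of their chords cannot meet the same regular cell. Indeed, chords of opposite types would cross, and chords of the same type would share a vertex by Lemma \ref{lem:singular}. If two of the chords meet a singular cell, then the arcs contain disjoint sets of vertices and cut off disjoint subtrees. So the sets $H(A)$ are disjoint, and $\Omega_\lambda$ is a plane.

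Suppose that $(p_n,\lambda_n)\to(p,\lambda)$, with $p_n\in H(A_n)$ for a frontier arc $A_n$ of $\lambda_n$. Along a subsequence, $A_n$ converges to an arc $A$ that is collapsed by $\lambda$ and spanned by a stable or unstable chord. By Lemma \ref{lem:straddle}(2), $A$ lies in a frontier arc of $\lambda$. Moreover $p\in H(A)$. This is clear unless $p\in T_o$ and the chords of $A_n$ approach a side of a polygon at $o$ from outside. In that case either $A_n\subset A$ or $T_o\subset H(A)$. So $W$ is open.

If $\lambda$ fails to see $\ell$ or $m$, then that chord lies in a frontier arc $A$ of $\lambda$, and $p\in H(A)$. So $I(p)\subset I(\ell,m)$.

Conversely, suppose that $\lambda\in I(\ell,m)$ has an $s$-arc $A$ with $p\in H(A)$. Then the chord of $A$ meets the cell of $p$, so it is one of finitely many chords in the class of $\ell$. It crosses $m$. This is clear at a regular cell. At a singular cell it holds because, by (B1), the chord ends at the stable prong of the quadrant at the corner $(\ell,m)$. Hence the leaves having such an arc form a closed upper set in $I(\ell,m)$. By Lemma \ref{lem:interval}, this set omits all low leaves. The leaves having a $u$-arc $A$ with $p\in H(A)$ likewise form a closed lower set that omits all high leaves. The two sets are disjoint by the first paragraph, so their complement $I(p)$ is a nonempty open interval.
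\end{proof}

Thus $W$ is a Hausdorff $3$-manifold, and it is an oriented line bundle over $\orb^\sharp$. It is foliated by the planes $\Omega_\lambda\times\{\lambda\}$, with leaf space $\LL$, and the fibers are transverse to this foliation.

\begin{lemma}\label{lem:vertex}
If $\gamma$ is a vertex of $T_o$, then $g\lambda>\lambda$ for every $\lambda\in I(\gamma)$.
\end{lemma}

\begin{proof}
Let $(\ell,m)$ be a corner of $\gamma$. By Lemmas \ref{lem:sequence} and \ref{lem:sector}, any fixed leaf of $I(\ell,m)$ has an $s$-arc that splits the vertices nontrivially. By Lemma \ref{lem:pinch}, its shadow meets $T_o$ in a single open edge. So $g$ has no fixed leaf in $I(\gamma)$.

If $I(\gamma)$ is cofinal in $I(\ell,m)$, apply Lemma \ref{lem:top}. Otherwise its top end converges to a fixed leaf of $I(\ell,m)$ having an $s$-arc $A$ with $\gamma\in H(A)$. The endpoints of $A$ are sinks, so $A$ lies in the attracting fiber, and we apply Lemma \ref{lem:holonomy}.
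\end{proof}

\begin{proposition}\label{prop:proper}
The action of $G$ on $W$ is properly discontinuous.
\end{proposition}

\begin{proof}
Suppose that $(p_n,\lambda_n)\to(p,\lambda)$ and $g_n(p_n,\lambda_n)\to(q,\mu)$ in $W$, with the $g_n$ distinct. We may take the $p_n$ to be generic, with chords $\ell_n,m_n$. We may also assume that these converge to a corner $(\ell,m)$ of $p$, and that their translates converge to a corner $(\ell',m')$ of $q$.

Apply Lemma \ref{lem:sequence}. Let $A$ be the $s$-arc of $\lambda$ containing $Q$, and let $B$ be the $u$-arc of $\mu$ containing $Q'$. By Lemma \ref{lem:sector}(1), the chord of $A$ meets the cell of $p$. Since $p\notin H(A)$, the point $p$ lies in a tree $T_o$. Likewise $q$ lies in a tree $T_{o'}$.

We claim that $g_no=o'$ for large $n$. There are consecutive vertices $w',v,w,v'$ at $o$, in one of the two directions around $S$, with $\ell=(v,v')$ and $m=(w',w)$. The arc $A$ has $v$ as an endpoint and omits $v'$. So $Q$ is the sector between $w'$ and $v$, and the polygon $V^u(o)$ lies on the same side of $m$ as the opposite sector. By the mirror argument, $V^u(o')$ lies on the same side of $m'$ as $Q'$. So if we travel along $\ell_n$ from $m_n$ toward the sector opposite $Q$, we cross both $V^u(o)$ and $g_n^{-1}V^u(o')$.

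Suppose that $g_n^{-1}V^u(o')$ comes strictly first, for infinitely many $n$. Then the chord of $g_n^{-1}B$ separates $m_n$ from $m$, so it converges to $m$. But for $\mu^-<\mu$ this chord is not seen by $g_n^{-1}\mu^-$. This contradicts Lemma \ref{lem:sequence}(2).

Suppose instead that $V^u(o)$ comes strictly first, for infinitely many $n$. Let $w$ and $w''$ be the two omitted vertices adjacent to $A$. They are distinct, and the chord $(w,w'')$ crosses $\ell$. Its image under $g_n$ separates $g_nm_n$ from $m'$, so it converges to $m'$. As in the proof of Lemma \ref{lem:pinch}, the fiber containing $A$ contains neither $w$ nor $w''$. By Lemma \ref{lem:sequence}(3), $\mu$ does not see $m'$, which is a contradiction. This proves the claim.

After passing to a subsequence and composing with a fixed element, we have $o'=o$ and $g_n=g^{-k_n}$. Exchanging the two sequences if necessary, $k_n\to\infty$. Take $\gamma$ from (B2). No $s$-arc of $\lambda$ cuts off $\gamma$, since it would also cut off $p$. So $\lambda$ lies in or below $I(\gamma)$. Similarly $\mu$ lies in or above $I(\gamma)$. Hence there are $\kappa_0,\kappa_1\in I(\gamma)$ such that, for large $n$,
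\[
\kappa_0<g^{-k_n}\lambda_n<g^{-k_n}\kappa_1 .
\]
This contradicts Lemma \ref{lem:vertex}.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{mainthm}]
If $\FF$ is $\R$-covered or has one-sided branching, then it is transverse to a pseudo-Anosov flow by \cite{Cal00, Fen02, Cal03}. So assume two-sided branching.

By Proposition \ref{prop:proper}, $N=W/G$ is an aspherical $3$-manifold with fundamental group $G$. It is closed because $H_3(G)\ne0$. It carries a foliation $\FF'$ with leaf space $\LL$, and a transverse flow $\psi$ with flowspace $\orb^\sharp$. We show that $(N,\FF')$ is homeomorphic to $(M,\FF)$, and that $\psi$ is a dynamic blowup of a pseudo-Anosov flow.

\emph{The foliation.} The foliation $\FF'$ is taut, since this depends only on the action on $\LL$. So we may make its leaves hyperbolic \cite{Cal01, Can}. Partitions of unity and leafwise centers of mass give continuous equivariant maps $W\to\wt M$ and $\wt M\to W$ inducing the identity on $\LL$. By cocompactness they are leafwise coarsely Lipschitz, and their compositions move points a bounded leafwise distance.

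So they are uniform quasi-isometries on leaves, and they induce homeomorphisms of the ideal circles that vary continuously with the leaf. The Douady--Earle extension \cite{DE} of a circle homeomorphism is a homeomorphism of the disk, is conformally natural, and depends continuously on the boundary map. Applying it leafwise gives an equivariant homeomorphism $W\to\wt M$ carrying leaves to leaves.

\emph{Blowing down.} The orbits over $T_o$ project to a compact invariant subset of $N$. Its recurrent orbits lie over the vertices. By Lemma \ref{lem:vertex}, these are all positive multiples of one generator of $\Stab(o)$. By Schwartzman's criterion \cite{Sch}, we can reparametrize $\psi$ so that each of these sets has an equivariant time function.

Choose a section of $W\to\orb^\sharp$ that is a level set of the time function over each tree. In the resulting coordinates $W=\orb^\sharp\times\R$, an element $h$ acts by $(p,t)\mapsto(hp,t+\theta(h,p))$, where $\theta(h,\cdot)$ is constant on each tree. The action therefore descends to a proper cocompact action on $\orb\times\R$. Let $\phi$ be the vertical flow on the quotient.

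\emph{Expansivity.} Choose small tubes around the singular orbits. An orbit whose forward ray stays near one of these tubes lies in the corresponding stable class. Cover the complement of the tubes by finitely many boxes $R\times J\subset W$, where $R$ is a compact product rectangle without singular points and $J$ is a compact interval.

Suppose that two distinct lifted orbits $p,p'$ stay very close for all time, after reparametrization. Up to mirror image, their stable classes differ. Then $p$ leaves the tubes at arbitrarily late times. So there are translates $R_n\times J_n$ of the boxes, leaving every compact set, with $p,p'\in R_n$ and with increasing leaves $\kappa_n\in J_n$.

The unstable segment $\sigma$ from $p$ to the stable class of $p'$ lies in every $R_n$. Hence $\kappa_n$ is cofinal in $I(z)$ for every $z\in\sigma$. On the other hand, $s$-chords are dense in $\Lambda^s$, so the $s$-chord of some leaf $\lambda$ crosses the interior of $\sigma$. A point $z'\in\sigma$ just on one side of it lies in $\Omega_\lambda$, so $\kappa_n>\lambda$ for large $n$. A point $z\in\sigma$ on the other side lies in the shadow of no leaf above $\lambda$. This is a contradiction, so $\phi$ is expansive.

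An expansive flow on a closed $3$-manifold is a topological pseudo-Anosov flow \cite{IM, Pat}. It is transitive because $G$ contains no $\Z^2$ \cite{BBM}, and hence it is orbit equivalent to a smooth pseudo-Anosov flow \cite{Sha, AT}. By construction, $\psi$ is a topological dynamic blowup of $\phi$ along the trees $T_o$.

Finally, let $\phi^\sharp$ be a standard dynamic blowup of the smooth flow along the same trees. Its flowspace satisfies (B1) and (B2), so we may repeat the construction using it as $\orb^\sharp$. Then $\psi$ and $\phi^\sharp$ have the same flowspace with the same action. They are orbit equivalent by the usual averaging argument \cite{Bar}. Transporting the flow to $M$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leftmost}]
Collapsing the cells in the closed disk compactifies $\orb$ by $S$. The stable and unstable rays converge to the vertices of their classes. These vertices are dense because the gaps are finite, and each point of $S$ is the limit of at most two rays. These properties characterize $\del\orb$ \cite[Theorem 3]{Bon}, which proves (1).

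Two rays making a perfect fit have a common endpoint, so (2) is Proposition \ref{prop:nobad}. The frontier components of $\Omega_\lambda$ correspond to the frontier arcs of $\lambda$. Two of these share an endpoint only when they are the two halves of one fiber, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Gabai and Li \cite{GL} prove that $M$ carries only finitely many pseudo-Anosov flows up to orbit equivalence. Choose one from each class, together with its reverse, and apply Theorem \ref{mainthm}.
\end{proof}

\begin{thebibliography}{LMT26}

\bibitem[AT24]{AT} I. Agol and C. C. Tsang, \emph{Dynamics of veering triangulations: infinitesimal components of their flow graphs and applications}, Algebr. Geom. Topol. 24 (2024).

\bibitem[Bar95]{Bar} T. Barbot, \emph{Caract\'erisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles}, Ergodic Theory Dynam. Systems 15 (1995).

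\bibitem[BBM24]{BBM} T. Barthelm\'e, C. Bonatti, and K. Mann, \emph{Non-transitive pseudo-Anosov flows}, arXiv:2411.03586.

\bibitem[BFM]{BFM} T. Barthelm\'e, S. Fenley, and K. Mann, \emph{Reconstructing flows from the orbit space}, preprint.

\bibitem[Bon23]{Bon} C. Bonatti, \emph{Action on the circle at infinity of foliations of $\R^2$}, preprint, 2023.

\bibitem[BR26]{BR} E. Buckminster and A. Rosevear, \emph{Foliations forcing closed orbits}, arXiv:2610.10558.

\bibitem[Buc26]{Buc} E. Buckminster, \emph{Cannon--Thurston maps for Anosov foliations}, arXiv:2604.21201.

\bibitem[BWZ24]{BWZ} H. Baik, C. Wu, and B. Zhao, \emph{Reconstruction of Anosov flows from infinity}, arXiv:2407.07634.

\bibitem[Cal00]{Cal00} D. Calegari, \emph{The geometry of $\R$-covered foliations}, Geom. Topol. 4 (2000).

\bibitem[Cal01]{Cal01} D. Calegari, \emph{Leafwise smoothing laminations}, Algebr. Geom. Topol. 1 (2001).

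\bibitem[Cal03]{Cal03} D. Calegari, \emph{Foliations with one-sided branching}, Geom. Dedicata 96 (2003).

\bibitem[Cal06]{Cal06} D. Calegari, \emph{Promoting essential laminations}, Invent. Math. 166 (2006).

\bibitem[Can93]{Can} A. Candel, \emph{Uniformization of surface laminations}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993).

\bibitem[CD03]{CD} D. Calegari and N. M. Dunfield, \emph{Laminations and groups of homeomorphisms of the circle}, Invent. Math. 152 (2003).

\bibitem[DE86]{DE} A. Douady and C. J. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986).

\bibitem[Fen02]{Fen02} S. R. Fenley, \emph{Foliations, topology and geometry of 3-manifolds: $\R$-covered foliations and transverse pseudo-Anosov flows}, Comment. Math. Helv. 77 (2002).

\bibitem[Fen09]{Fen09} S. R. Fenley, \emph{Geometry of foliations and flows I: almost transverse pseudo-Anosov flows and asymptotic behavior of foliations}, J. Differential Geom. 81 (2009).

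\bibitem[FL]{FL} S. Frankel and M. P. Landry, \emph{From quasigeodesic to pseudo-Anosov flows}, preprint.

\bibitem[FLT26]{FLT} S. R. Fenley, M. P. Landry, and S. J. Taylor, \emph{Simultaneous universal circles and continuous extension}, arXiv:2607.05703.

\bibitem[Fra13]{Fra} S. Frankel, \emph{Quasigeodesic flows and M\"obius-like groups}, J. Differential Geom. 93 (2013).

\bibitem[GK98]{GK} D. Gabai and W. H. Kazez, \emph{Group negative curvature for 3-manifolds with genuine laminations}, Geom. Topol. 2 (1998).

\bibitem[GL26]{GL} D. Gabai and L. Q. Li, \emph{Finiteness of Anosov and pseudo-Anosov flows on hyperbolic 3-manifolds}, arXiv:2610.24190.

\bibitem[IM90]{IM} T. Inaba and S. Matsumoto, \emph{Nonsingular expansive flows on 3-manifolds and foliations with circle prong singularities}, Japan. J. Math. 16 (1990).

\bibitem[LMT24]{LMTst} M. P. Landry, Y. N. Minsky, and S. J. Taylor, \emph{Transverse surfaces and pseudo-Anosov flows}, arXiv:2406.17717.

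\bibitem[LMT26]{LMTuc} M. P. Landry, Y. N. Minsky, and S. J. Taylor, \emph{Simultaneous universal circles}, 2026.

\bibitem[LT26]{LT} M. P. Landry and S. J. Taylor, \emph{The Transverse Finiteness Conjecture for pseudo-Anosov flows via universal circles}, arXiv:2611.33320.

\bibitem[Mos92]{Mos92} L. Mosher, \emph{Dynamical systems and the homology norm of a 3-manifold II}, Invent. Math. 107 (1992).

\bibitem[Mos96]{Mos96} L. Mosher, \emph{Laminations and flows transverse to finite depth foliations}, manuscript, 1996.

\bibitem[Pat93]{Pat} M. Paternain, \emph{Expansive flows and the fundamental group}, Bol. Soc. Brasil. Mat. 24 (1993).

\bibitem[Sch57]{Sch} S. Schwartzman, \emph{Asymptotic cycles}, Ann. of Math. 66 (1957).

\bibitem[Sha20]{Sha} M. Shannon, \emph{Dehn surgeries and smooth structures on 3-dimensional transitive Anosov flows}, PhD thesis, Universit\'e de Bourgogne, 2020.

\bibitem[Thu98]{Thu} W. P. Thurston, \emph{Three-manifolds, foliations and circles, II}, manuscript, 1998.

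\end{thebibliography}

\end{document}
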